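# Universal covers of closed manifolds, cohomology of groups and functions that outgrow the hyperarithmetical hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two closed smooth $n$-manifolds, how hard is it to decide whether their universal covers are diffeomorphic? We prove that for every $n\ge4$ this problem is $\Sigma^1_1$-complete. In particular, no iterate of the halting oracle solves it. This remains true when one manifold is fixed and both fundamental groups are hyperbolic. We construct two closed Riemannian $4$-manifolds with diffeomorphic universal covers such that every homeomorphism between the covers stretches the ball of radius $r$ by more than any hyperarithmetical function of $r$.

We also determine all sequences of integral Betti numbers, in degrees $k\ge3$, of finitely presented groups. They are exactly the partial $\Pi^1_1$ functions. Consequently, the largest rank of a finitely generated group $H^k(G;\mathbf Z)$, where $G$ has a presentation of length $\le N$, grows faster than every hyperarithmetical function of $N$. These results answer a question of Nabutovsky and Weinberger.

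**Keywords:** Universal covers, fundamental group at infinity, cohomology of finitely presented groups, analytic hierarchy, busy beaver function.

## 0. Introduction.

In [16] A. Nabutovsky and S. Weinberger drew some striking consequences from the work of G. Baumslag, E. Dyer and C. Miller [1] on the homology of finitely presented groups. Let $B_k$ be the busy beaver function for machines with the oracle $\mathbf 0^{(k-1)}$. They showed that in each degree $\ge3$ the largest finite Betti number of a group with a presentation of length $\le N$ grows as $B_3$ (see also [15]). A related question led them to $B_5$. They asked whether natural problems outside of logic can lead to much faster growth, and in particular into Kleene's analytic hierarchy. They suggested dynamical systems as a place to look.

We show that such problems occur in the topology of closed manifolds and in the cohomology of finitely presented groups. Consider the following questions. Do two given closed manifolds have the same universal cover? If so, how badly must a homeomorphism between the covers distort distances? How large can the rank of $H^k(G;\mathbf Z)$ be, when this group is finitely generated?

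The first two questions are answered by Theorems 3.1 and 3.2. In dimensions $n\ge4$ the first is complete for the class $\Sigma^1_1$, the largest complexity that its logical form allows. The unavoidable distortion can exceed every hyperarithmetical function, and hence every $B_k$. For comparison, the PL homeomorphism problem for closed manifolds is unsolvable by Markov's theorem [14], but the halting oracle solves it. Our manifolds have hyperbolic fundamental groups, for which even the isomorphism problem is solvable [4]. The bound $n\ge4$ is optimal: by geometrization, the universal cover of a closed $3$-manifold is determined by its number of ends, which is computable.

The third question is answered in section 5. Replacing homology by cohomology changes the growth from $B_3$ to that of the busy beaver function of hyperarithmetical computation (Theorem 5.2). Theorem 5.1 is a complete realization theorem, the cohomological counterpart of what is sought in Question 3.4 of [16].

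The closest earlier result known to us is due to R. Downey and A. Montalbán [6]. They proved that isomorphism of computable torsion-free abelian groups is $\Sigma^1_1$-complete, and deduced the same for isomorphism of homology groups of finitely presented groups. Complete analytic problems are also known for tilings [10], automatic structures [12] and measure preserving transformations [7]. For covers of closed manifolds it is not enough to find a complicated invariant. One must also produce a diffeomorphism from an isomorphism of the invariants, however wild that isomorphism is. Most of our work goes into this.

We use M. Davis's reflection trick and adapt his computation of the fundamental group at infinity [5]. We also use the Rips construction [20], the classical coding of trees by abelian $2$-groups (cf. [8]), and a proper version of the stable classification of boundaries of thickenings (cf. [13]).

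We do not know whether Theorem 3.1 holds for closed aspherical manifolds, or for the homeomorphism problem for boundaries of hyperbolic groups.

## 1. Finitely presented groups and their topology at infinity.

A *recursive presentation* has countably many generators and a recursively enumerable set of relators. We write $A^{(\infty)}$ for the direct sum of countably many copies of $A$. We need three theorems in their effective forms.

**(H)** [11] From a recursive presentation of a group one can compute a finite presentation of a group containing it, together with the images of the generators.

**(BDM)** ([1]; see [16, sections 1 and 3]) From a finite presentation of $G$ one can compute recursive presentations of all the groups $H_k(G)$. Conversely, from a recursively presented sequence $A_3,A_4,\dots$ of torsion-free abelian groups one can compute a finite presentation of a group $G$ with $H_1(G)=H_2(G)=0$ and $H_k(G)\cong A_k$ for $k\ge3$.

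**(R)** [20] From a finite presentation of $P$ one can compute a finite presentation of a torsion-free hyperbolic group $Q$, an epimorphism $Q\to P$ with infinite kernel, and a finite generating set of the kernel.

For the following notions see [9]. Let $X$ be a one-ended locally finite complex. The fundamental groups of its connected neighbourhoods of infinity, based along a proper ray, form a pro-group $\pi_1^\infty(X)$. If it is isomorphic to a tower of surjections, $X$ is called *semistable*, and $\pi_1^\infty(X)$ does not depend on the ray. Define also
$$\tau(X)=\varinjlim_C\ \mathrm{Ext}(H_1(X\setminus C),\mathbf Z),$$
where $C$ runs over compact subsets. This is a proper homotopy invariant, and it is determined by $\pi_1^\infty(X)$. If $X$ is simply connected and $C$ is a finite subcomplex, then $H_1(X\setminus C)$ is finitely generated, so the corresponding term is finite.

For a one-ended finitely presented group $G$, define $\pi_1^\infty(G)$ and $\tau(G)$ using any simply connected complex on which $G$ acts properly and cocompactly.

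## 2. Some facts about the analytic hierarchy.

We refer to [21] for this material. A condition is $\Sigma^1_1$ if it has the form "there is $u:\mathbf N\to\mathbf N$ such that $\dots$", followed by an arithmetical condition. Negations of such conditions are $\Pi^1_1$. A function is *hyperarithmetical* if its graph is both $\Sigma^1_1$ and $\Pi^1_1$. Every $B_k$ is hyperarithmetical. We say that $f$ *dominates* $g$ if $f(r)>g(r)$ for all large $r$.

A *tree* is a set of finite sequences of natural numbers that is closed under initial segments. It is *well-founded* if it has no infinite path. Every $\Sigma^1_1$ set of numbers reduces computably to the set of primitive recursive trees having an infinite path. We use two further facts.

**(K1)** Every member of a countable $\Sigma^1_1$ set of functions is hyperarithmetical.

**(K2)** If $R(n,u)$ is $\Pi^1_1$, then so is "there is a hyperarithmetical $u$ with $R(n,u)$".

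For a tree $S$, let $C_S$ be the abelian group generated by its nodes, with relations $\emptyset=0$ and $2\sigma=\sigma^-$. Here $\sigma^-$ is the parent of $\sigma$. Each element is uniquely a sum of distinct nonempty nodes, and we say that these nodes *occur* in it. A *divisible chain* is a sequence $z_1,z_2,\dots$, not identically zero, with $2z_{k+1}=z_k$.

Let $S\wedge T$ be the tree of pairs of nodes of equal length. Enumerate the primitive recursive trees as $S_0,S_1,\dots$. For a primitive recursive tree $T$ put
$$A_*=\Big(\bigoplus_e C_{S_e}\Big)^{(\infty)},\qquad A_T=\Big(\bigoplus_e C_{S_e\wedge T}\Big)^{(\infty)} .$$
These are recursively presented torsion groups, and $A_*$ contains a computable divisible chain.

**Lemma 2.1.**
(a) Let $(z_k)$ be a divisible chain in $C_S$ with $z_{k_0}\neq0$. Then $S$ has an infinite path $p$ such that, for every $k\ge k_0$, $p(k-k_0)$ is an entry of a node occurring in $z_k$.

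(b) If $T$ is well-founded, then $A_T$ has no divisible chain. Otherwise $A_T\cong A_*$.

**Proof.** Doubling an element and carrying only replaces nodes by their ancestors. So each node occurring in $z_k$ has a proper extension occurring in $z_{k+1}$. This proves (a) and the first part of (b).

The group $A_T$ is always a direct summand of $A_*$. An infinite path in $T$ makes $S_e$ a retract of $S_e\wedge T$, and then $A_*$ is also a direct summand of $A_T$. Each of the two groups is isomorphic to its own square, so both are isomorphic to $A_*\oplus A_T$. QED.

## 3. Universal covers of closed manifolds.

Fix $n\ge4$, and write $\tilde X$ for the universal cover of $X$.

**Theorem 3.1.** There are a closed smooth $n$-manifold $X_*$ and an algorithm that assigns a closed smooth $n$-manifold $X_T$ to each primitive recursive tree $T$, with the following properties.

(a) All these manifolds have torsion-free hyperbolic fundamental groups.

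(b) If $T$ has an infinite path, then $\tilde X_T$ is diffeomorphic to $\tilde X_*$.

(c) If $T$ is well-founded, then $\tilde X_T$ is not properly homotopy equivalent to $\tilde X_*$.

**Corollary 3.1.1.** The problems of deciding whether two closed smooth $n$-manifolds have diffeomorphic, homeomorphic, or properly homotopy equivalent universal covers are $\Sigma^1_1$-complete.

Indeed, each problem asks for maps, which can be coded by a function $\mathbf N\to\mathbf N$, subject to arithmetical conditions. So each is $\Sigma^1_1$, and Theorem 3.1 gives completeness. The proof will show that the isomorphism problem for fundamental groups at infinity of one-ended hyperbolic groups is $\Sigma^1_1$-complete as well.

**Theorem 3.2.** There are closed Riemannian $n$-manifolds $X$ and $X'$ with diffeomorphic universal covers and the following property. Let $\mathcal B_r$ be the ball of radius $r$ about a fixed point of $\tilde X$. For every homeomorphism $h:\tilde X\to\tilde X'$, the function $r\mapsto\mathrm{diam}\,h(\mathcal B_r)$ dominates every hyperarithmetical function.

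Both theorems follow from two propositions. The first is proved in section 4.

**Proposition 3.3.** There is an algorithm that assigns to a recursive presentation of a torsion abelian group $A$ a finite presentation of a torsion-free hyperbolic group $G_A$. This group is one-ended and semistable, and:

(i) if $A\cong A'$, then $\pi_1^\infty(G_A)\cong\pi_1^\infty(G_{A'})$;

(ii) there is an isomorphism $\tau(G_A)\cong A^{(\infty)}$ with arithmetical graph.

A *thickening* $N(K)$ of a locally finite $2$-complex $K$ is a parallelized $(n+1)$-dimensional handlebody with one handle for each cell, attached as the cells are. A thickening of a subcomplex extends to a thickening of $K$. Indeed, attaching circles can be made disjoint by general position, and framings can be chosen so that the parallelization extends, because $\pi_1SO(n-1)\to\pi_1SO(n+1)$ is onto.

For a finitely presented group $G$ with presentation complex $K$, put
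$$X(G)=\partial N(K)\,\#\,(S^2\times S^{n-2}).$$
The dual handles of $N(K)$ have index at least $3$. Hence $\pi_1X(G)=G$.

**Proposition 3.4.** If $G$ and $G'$ are one-ended and semistable, and $\pi_1^\infty(G)\cong\pi_1^\infty(G')$, then $X(G)$ and $X(G')$ have diffeomorphic universal covers.

**Proof of Theorem 3.1.** Put $X_*=X(G_{A_*})$ and $X_T=X(G_{A_T})$. Part (b) follows from Lemma 2.1(b) and the two propositions. If $T$ is well-founded, then $\tau(\tilde X_*)$ has a divisible chain and $\tau(\tilde X_T)$ has none. This proves (c). QED.

**Proof of Theorem 3.2.** By (K2), the functions that dominate every hyperarithmetical function form a $\Sigma^1_1$ set. It is nonempty, since there are only countably many hyperarithmetical functions. Write it as the projection of the set of paths of a primitive recursive tree of pairs, and code each pair $(a,b)$ by a number $\ge a$. We obtain a tree $T$ that has infinite paths, all of which dominate every hyperarithmetical function. Take $X=X_*$ and $X'=X_T$.

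We may use combinatorial balls $\mathcal B_r$, $\mathcal B'_r$ in lifted triangulations, since this changes distances only linearly. Let $\tau_r\subset\tau(\tilde X)$ and $\tau'_r\subset\tau(\tilde X')$ be the finite subgroups coming from the complements of these balls. Let $f(r)$ be the least integer with $h(\mathcal B_r)\subset\mathcal B'_{f(r)}$. The isomorphism induced by $h$ carries $\tau_r$ into $\tau'_{f(r)}$.

By Proposition 3.3(ii) there are increasing arithmetical functions $g$ and $\varphi$ with the following properties. First, $\tau(\tilde X)$ has a divisible chain $(z_k)$ with $z_k\in\tau_{g(k)}$. Second, $\varphi(r)$ bounds the $T$-entries of all nodes occurring in components of elements of $\tau'_r\subset A_T^{(\infty)}$.

Transport $(z_k)$ by $h$ and project it to a summand $C_{S_e\wedge T}$ in which it is not zero. Lemma 2.1(a) gives a number $k_0$ and a path $p$ in $T$ with
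$$p(k-k_0)\le\varphi(f(g(k)))\qquad(k\ge k_0).$$
Let $u$ be any increasing hyperarithmetical function. For large $k$ we have $p(k-k_0)>\varphi(u(g(k+1)))$, and therefore $f(g(k))>u(g(k+1))$. Since $f$ is nondecreasing, it dominates $u$. QED.

**Proof of Proposition 3.4.** To *stabilize* a one-ended $n$-manifold is to take connected sums with $S^2\times S^{n-2}$ at a closed discrete set of points. Any two infinite closed discrete sets are ambient isotopic, since their points can be paired by a locally finite family of disjoint arcs. The covers in question are already stabilized at an infinite set, so further stabilization does not change them. It suffices to show that they have a common stabilization.

Two operations on a one-ended $2$-complex $K$ will be used.

1. Add a locally finite family of cancelling pairs of cells, of dimensions $0,1$ or $1,2$. The corresponding handles cancel, so $\partial N(K)$ does not change.

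2. Attach $2$-cells along a family of loops that bounds a locally finite family of singular discs in $K$. This stabilizes $\partial N(K)$.

To check the second assertion, push the discs off the spine of $N(K)$ and into $\partial N(K)$, using $n+1\ge5$. As $n\ge4$, the resulting proper homotopy of the attaching circles can be made an ambient isotopy. It takes them to trivial circles in disjoint balls. The framings are trivial because the thickening is parallelized.

Now let $K$ and $K'$ be the universal covers of the two presentation complexes. The given isomorphism is induced by a proper cellular map $f:K\to K'$ (cf. [3]). To construct $f$, represent the isomorphism by compatible homomorphisms $\theta_k:\pi_1(K_k)\to\pi_1(K'_k)$, where $K_k$ and $K'_k$ are cofinal neighbourhoods of infinity, $K_0=K$ and $K'_0=K'$. Join the vertices of $K$ to the base ray by a locally finite family of paths. Each edge then determines a loop in some $K_k$, with $k$ tending to infinity. Send the vertices to the base ray of $K'$, and send each edge to a path in $K'_k$ representing the $\theta_k$-image of its loop. The boundary of a distant $2$-cell goes to a loop that is null-homotopic far away. So $f$ extends properly over the $2$-cells.

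Let $J$ be the $2$-skeleton of the mapping cylinder of $f$, and extend $N(K)\sqcup N(K')$ to $N(J)$. The complex $J$ is simply connected and one-ended. Both inclusions $K\subset J\supset K'$ induce isomorphisms of $\pi_1^\infty$. We show that $\partial N(K)$ and $\partial N(J)$ have a common stabilization. The same argument applies to $K'$.

Join the vertices $v\notin K$ to $K$ by a locally finite family of paths. For each such $v$ add an edge $\varepsilon_v$ parallel to its path, and a $2$-cell between the two. This is operation 1.

Each edge $e$ of $J$ not in $K$, prolonged by the edges $\varepsilon_v$ at its ends, is a path with endpoints in $K$. By surjectivity on $\pi_1^\infty$, these paths can be deformed into $K$ by a locally finite family of homotopies. For each $e$ attach a $2$-cell $d_e$ between the path and its deformation. This is operation 2. Call the result $J^+$.

On the other hand, adding to $K$ the pairs $(v,\varepsilon_v)$ and then the pairs $(e,d_e)$ is operation 1. It produces a complex $K^+$ containing the $1$-skeleton of $J^+$. The boundaries of the remaining $2$-cells bound a locally finite family of discs in $J^+$. By injectivity on $\pi_1^\infty$, they also bound such a family in $K^+$. So $J^+$ arises from $K^+$ by operation 2. Thus $\partial N(J^+)$ is a stabilization of both $\partial N(J)$ and $\partial N(K)$. QED.

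## 4. Hyperbolic groups with prescribed topology at infinity.

We prove Proposition 3.3. The difficulty lies in (i): an isomorphism $A\cong A'$ need not respect the given presentations in any way. We therefore encode $A$ by a canonical homogeneous structure, and realize that structure by surfaces whose boundary circles can be permuted arbitrarily.

**Step 1. A homogeneous presentation.** For a set $\Omega$ with a ternary relation $R$, let $V(\Omega,R)$ be the abelian group generated by $\Omega$, with relations $x+y=z$ for $(x,y,z)\in R$.

Put $A^+=A\oplus\mathbf Ze_1\oplus\mathbf Ze_2$. A pair of elements of $A^+$ is a *frame* if it projects to a basis of $\mathbf Z^2$. An element is *primitive* if it belongs to a frame. Let $\mathcal F(A)$ be the set of primitive elements, with the relation consisting of the triples $(u,v,u+v)$ for frames $(u,v)$.

**Lemma 4.1.** The natural map $V(\mathcal F(A))\to A^+$ is an isomorphism.

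**Proof.** Write $[u]$ for the generator corresponding to $u$. The frames $(u,v)$ and $(u+v,-u)$ give $[-u]=-[u]$. Euclid's algorithm then gives $[mu+lv]=m[u]+l[v]$ for every frame $(u,v)$ and all coprime $m,l$.

For $a\in A$ put $d_i(a)=[e_i+a]-[e_i]$. The frame $(e_1+a,e_2+b)$ shows that $d_1(a)+d_2(b)$ depends only on $a+b$. Hence $d_1$ and $d_2$ are one and the same homomorphism $d$. So
$$a+me_1+le_2\mapsto d(a)+m[e_1]+l[e_2]$$
is a section of the natural map. If $mm'+ll'=1$, then
$$a+me_1+le_2=m(e_1+m'a)+l(e_2+l'a).$$
Thus the section sends each primitive $u$ to $[u]$, and it is onto. QED.

Let $H=(A\times A)\rtimes GL_2(\mathbf Z)$ be the group of automorphisms of $A^+$ that fix $A$ pointwise. It acts transitively on frames. Let $H_0$ be the stabilizer of $e_1$. It is generated by the maps sending $e_2$ to $-e_2$, to $e_2+e_1$, and to $e_2+a$ for $a\in A$. Choose $\lambda,\mu\in H$ with $\lambda e_1=e_2$ and $\mu e_1=e_1+e_2$.

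By (H), embed $H$ in a finitely presented group $\bar H$. The amalgam $H'=H*_{H_0}\bar H$ is recursively presented. Embed it in a finitely presented group $P$. Multiplying $P$ by $\mathbf Z$, we may assume that $H'$ has infinite index. Put
$$\Omega=P/\bar H,\qquad R=\{(g\bar H,\ g\lambda\bar H,\ g\mu\bar H):g\in P\},$$
where $\lambda$ and $\mu$ are taken in the factor $H$ of $H'$.

**Lemma 4.2.** The isomorphism type of $(\Omega,R)$ depends only on that of $A$, and $V(\Omega,R)\cong(A\oplus\mathbf Z)^{(\infty)}$.

**Proof.** The structure is a disjoint union of infinitely many copies of the corresponding structure on $H'/\bar H$. In the Bass–Serre tree of $H'$, the neighbours of a vertex $gH$ correspond to $H/H_0$, and they form a copy of $\mathcal F(A)$. Every triple lies in such a copy.

So $H'/\bar H$ is a tree of copies of $\mathcal F(A)$ glued at single points, with infinitely many copies at each point. Since $\mathcal F(A)$ has a transitive automorphism group, this description determines the structure. By Lemma 4.1, the first copy contributes $A^+$ to $V$. Each further copy is attached along a primitive element, and contributes a complementary summand $A\oplus\mathbf Z$. QED.

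**Step 2. A complex made of surfaces.** Apply (R) to get $Q\to P$, and let $\Lambda\subset Q$ be the preimage of $\bar H$. Thus $Q/\Lambda=\Omega$. We can compute generators $k_1,\dots,k_m$ of $\Lambda$. The group $\Lambda$ is one-ended, because it has an infinite finitely generated normal subgroup of infinite index. Put $k_0=1$, and lift $\lambda,\mu$ to $Q$.

Let $L$ be the presentation complex of
$$\Big\langle c,t_1,t_2,a_0,b_0,\dots,a_m,b_m\ \Big|\ c\cdot t_1ct_1^{-1}\cdot t_2c^{-1}t_2^{-1}\cdot\prod_i[a_i,b_i]\Big\rangle .$$
It is a compact oriented surface whose three boundary circles have been identified with the circle $c$, with signs $+,+,-$. Map $\pi_1L$ to $Q$ by
$$a_i\mapsto k_i,\qquad b_i,c\mapsto1,\qquad t_1\mapsto\lambda^{-1},\qquad t_2\mapsto\mu^{-1}.$$
Let $\hat L$ be the associated, possibly disconnected, covering with group $Q$. Its vertex set $\hat L^0$ is $Q$.

The complex $\hat L$ consists of circles $c_g$, for $g\in Q$, and connected oriented surfaces indexed by $\Omega$. The circle $c_g$ contains exactly one vertex. It is glued to boundary circles of the surfaces $g\Lambda$, $g\lambda\Lambda$, $g\mu\Lambda$, with signs $+,+,-$. Each surface carries a free cocompact action of a conjugate of $\Lambda$, so it has one end. It has infinite genus because the handle $a_0,b_0$ lifts.

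**Lemma 4.3.** The homeomorphism type of $(\hat L,\hat L^0)$ depends only on the isomorphism type of $A$. The cokernel of the coboundary map $\delta:C^1_c(\hat L)\to C^2_c(\hat L)$ on finite cochains is $V(\Omega,R)$.

**Proof.** Each triple of $R$ corresponds to a countably infinite set of circles $c_g$, since the kernel of $Q\to P$ is infinite. So an isomorphism of structures $(\Omega,R)$ can be covered by a bijection of the circles. It remains to extend prescribed orientation preserving homeomorphisms of boundary circles over each pair of corresponding surfaces.

We use the back-and-forth argument of [19]. Call a compact connected subsurface *admissible* if its frontier is a single interior circle. Admissible subsurfaces exhaust a one-ended surface. The complement of one is connected and has infinite genus. So it can be enlarged to another by adding any prescribed number of handles and any prescribed finite set of boundary circles. By the classification of compact surfaces, we can extend a homeomorphism between admissible subsurfaces alternately on the two sides. In the limit it is defined everywhere and onto.

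For the last assertion, let $[g]$ be the cochain dual to the $2$-cell at $g$. The lifts of $a_i,t_1,t_2$ have zero coboundary. The lifts of $b_i$ give $[gk_i^{-1}]-[g]$, and $c_g$ gives $[g]+[g\lambda]-[g\mu]$. QED.

Let $\Gamma=\pi_1(\hat L/\hat L^0)$. Its generators are the edges of $\hat L$ and its relators are the $2$-cells. For a finite set $\Sigma$ of edges, let $\Gamma_\Sigma$ be the quotient in which all edges outside $\Sigma$ are killed. Define a pro-group
$$\Pi=\{\Gamma_\Sigma*\dots*\Gamma_\Sigma\ \ (j\text{ factors})\}_{j,\Sigma}.$$
Its bonding maps kill the last factors and are the quotient maps on the others.

The kernels of $\Gamma\to\Gamma_\Sigma$ are cofinal with the subgroups normally generated by paths that have endpoints in $\hat L^0$ and avoid a given compact set. The latter system is topologically invariant. By Lemma 4.3, therefore, *$\Pi$ depends only on the isomorphism type of $A$*.

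Also, $\mathrm{Ext}(\Gamma_\Sigma^{ab},\mathbf Z)$ is naturally the torsion subgroup of the cokernel of $\delta:\mathbf Z^\Sigma\to C^2_c(\hat L)$. Passing to the limit, and using that $A$ is a torsion group, we get
$$\varinjlim_{j,\Sigma}\mathrm{Ext}\big((\Gamma_\Sigma*\dots*\Gamma_\Sigma)^{ab},\mathbf Z\big)\cong\big(\mathrm{Tors}\,V(\Omega,R)\big)^{(\infty)}\cong A^{(\infty)}.\tag{1}$$
It remains to realize $\Pi$ at infinity of a hyperbolic group.

**Step 3. Reflections.** Let $Y$ be the presentation complex of $Q$. The covering of $Y\vee L$ with group $Q$ is $\tilde Y\cup\hat L$, glued along the vertices. Its fundamental group is $\Gamma$. The generator $e$ is represented by a loop $\gamma_e$ consisting of $e$ and a return path in $\tilde Y$. We choose these loops equivariantly.

Let $E$ be a triangulated regular neighbourhood of $Y\vee L$ in a Euclidean space of dimension at least $6$, and let $\hat E$ be its covering with group $Q$. P. Przytycki and J. Świątkowski [18, section 2] give a rule for subdividing any simplicial complex of dimension $\le3$, simplex by simplex, into a flag complex with no empty squares. (An empty square is a $4$-cycle without a diagonal.) Apply it to the $3$-skeleton of $E$, and let $M$ be the resulting triangulation of the $3$-skeleton of $\hat E$.

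Thus $M$ is flag, has no empty squares, and $\pi_1M=\Gamma$. The group $Q$ acts on it freely and cocompactly, and the vertices of each simplex lie in distinct orbits. We regard the $\gamma_e$ as an equivariant family of edge loops in $M$.

**Lemma 4.4.** For every closed simplex $\sigma$ of $M$, the space $M\setminus\sigma$ is connected, and $\pi_1(M\setminus\sigma)\to\pi_1M$ is an isomorphism.

**Proof.** The same statement for $\hat E$ holds by general position. We obtain $\hat E\setminus\sigma$ from $M\setminus\sigma$ by attaching the contractible sets $\rho\setminus\sigma$ along $\partial\rho\setminus\sigma$, where $\rho$ runs over the simplices of $\hat E$ of dimension $\ge4$.

Subdivided faces are full subcomplexes of a subdivided simplex. Otherwise the rule would not give a simplicial complex when applied to two simplices sharing that face. So $\sigma\cap\rho$ is empty or a face of $\sigma$. Hence $\partial\rho\setminus\sigma$ is a sphere of dimension $\ge3$, possibly with a PL cell removed, and it is simply connected. Now apply van Kampen's theorem. QED.

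Let $S$ be the vertex set of $M$. Let $W$ be the right-angled Coxeter group generated by $S$, in which adjacent vertices commute, and put $G=W\rtimes Q$.

Attach a $2$-cell to $M$ along each $\gamma_e$. The result is a simply connected complex $Z$ with a free cocompact action of $Q$. Let $M_s$ be the closed star of $s\in S$ in the barycentric subdivision of $M$. For $I\subset S$ put $M^I=\bigcup_{s\in I}M_s$. If $\sigma$ is a simplex, then $M^\sigma$ is contractible, and $M^{S\setminus\sigma}$ is a deformation retract of $M\setminus\sigma$.

Following [5], form
$$U=(W\times Z)/\sim,\qquad (w,z)\sim(ws,z)\ \text{ for }z\in M_s.$$
This complex is locally finite, and $G$ acts on it properly and cocompactly. The subcomplexes $wZ$ are called *chambers*.

**Lemma 4.5.** The complex $U$ is simply connected and one-ended, and $\pi_1^\infty(U)\cong\Pi$.

**Proof.** Enumerate $W$ as $w_1=1,w_2,\dots$ so that every element comes after all prefixes of its reduced words. The generators that shorten $w_j$ on the right span a simplex $\sigma_j$. The chamber $w_jZ$ meets the earlier chambers in $D_j=w_jM^{\sigma_j}$, and it meets the later ones in $C_j=w_jM^{S\setminus\sigma_j}$. Since $D_j$ is contractible for $j>1$, the complex $U$ is simply connected.

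Let $F_j$ be the intersection of the union of the first $j$ chambers with the union of the remaining ones. Then $F_1=M$. For $j>1$ put $F'=F_{j-1}\cap F_j$. We have
$$F_{j-1}=F'\cup D_j,\qquad F_j=F'\cup C_j,\qquad w_jM=C_j\cup D_j,$$
and in all three unions the intersection is $\partial_j=C_j\cap D_j$.

By Lemma 4.4, $C_j$ is connected and $\pi_1C_j\cong\pi_1(w_jM)=\Gamma$. As $D_j$ is contractible, it follows that $\partial_j$ is connected and that $\pi_1\partial_j\to\pi_1C_j$ is trivial. So $F_j$ is connected, and van Kampen's theorem gives
$$\pi_1F_j=\big(\pi_1F'/\langle\!\langle\pi_1\partial_j\rangle\!\rangle\big)*\pi_1C_j=\pi_1F_{j-1}*\Gamma .$$
The inclusion $F_j\subset F_{j-1}\cup w_jZ$ induces the projection onto the first factor. Here base points are taken far along a proper ray in $F_1$, whose tail lies in every $F_j$. By induction, $\pi_1F_j$ is a free product of $j$ copies of $\Gamma$, compatibly with these projections.

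Fix $j$. Take $\Sigma$ so large that the loops $w_i\gamma_e$, with $i\le j$ and $e\notin\Sigma$, miss the compact sets $D_2,\dots,D_j$. These loops lie in $F_j$, and $w_i\gamma_e$ is conjugate to the generator $e$ of the $i$th free factor. Let $U_{j,\Sigma}$ be the union of $F_j$, all chambers after the $j$th, and the $2$-cells attached along these loops.

The complexes $U_{j,\Sigma}$ are connected and form a cofinal system of neighbourhoods of infinity. Adding the later chambers to $F_j$ does not change its fundamental group, since they are simply connected and are attached along contractible sets. So $\pi_1U_{j,\Sigma}$ is the free product of $j$ copies of $\Gamma_\Sigma$, and the bonding maps are those of $\Pi$. QED.

**Lemma 4.6.** The group $G$ is hyperbolic.

**Proof.** We first show that the Cayley graph of $(W,S)$, which has infinite valence, is hyperbolic. Take prefixes $u,u'$ of equal length of two reduced words for the same element. Such words differ by commutations. So $u=vx$ and $u'=vy$, where $x$ and $y$ are reduced words of equal length, and every letter of $x$ is adjacent in $M$ to every letter of $y$.

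Since $M$ has no empty squares, the letters of one of $x,y$ commute pairwise. That word then has length at most $4$. So $u$ and $u'$ are at distance at most $8$, and geodesic bigons are uniformly thin. The Cayley graph is a median graph. Comparing each side of a triangle with a geodesic through the median shows that triangles are uniformly thin.

Consequently, a loop of length $\ell$ decomposes into $O(\ell)$ loops of bounded length [2, III.H.2]. A trivial word of length $b$ in $W$ has area at most $b^2$. Hence the Coxeter presentation of $W$ satisfies a linear isoperimetric inequality.

The group $G$ has a finite presentation relative to $Q$, with one generator for each orbit of vertices of $M$, and one relator for each orbit of vertices or edges. A relative word of length $\ell$ representing $1$ can be rewritten, without using these relators, as a trivial word of length $\le\ell$ in $W$. So the relative Dehn function is linear, and $G$ is hyperbolic relative to $Q$. Since $Q$ is hyperbolic, so is $G$ [17, Corollary 2.41]. QED.

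**Proof of Proposition 3.3.** Let $G_A$ be the kernel of the homomorphism $G\to(\mathbf Z/2)^{S/Q}$ that kills $Q$ and sends each $s\in S$ to its orbit. An element of finite order in $G$ lies in $W$ and is conjugate into the subgroup generated by a simplex. Such subgroups inject into $(\mathbf Z/2)^{S/Q}$, so $G_A$ is torsion-free. It has finite index in $G$, so it is hyperbolic. All steps are effective, and the Reidemeister–Schreier process gives a finite presentation.

By Lemma 4.5, $G_A$ is one-ended and semistable, and $\pi_1^\infty(G_A)\cong\Pi$. Step 2 now gives (i), and formula (1) gives the isomorphism in (ii).

This isomorphism is explicit once we have chosen the enumeration of $W$, representing loops in the $F_j$, and coset representatives in $P$ and $H'$. Each choice can be made by taking the first object with an arithmetical property. So the graph of the isomorphism is arithmetical. QED.

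## 5. Integral Betti numbers and even faster growth.

**Definitions.**

1. The $k$th *integral Betti number* $\beta^k(G)\in\mathbf N\cup\{\infty\}$ is the rank of $\mathrm{Hom}(H_k(G),\mathbf Z)$. Equivalently, it is the rank of the image of $H^k(G;\mathbf Z)$ in $H^k(G;\mathbf Q)$. It equals the usual Betti number when $H_k(G)$ is finitely generated.

2. A function $f$ with values in $\mathbf N\cup\{\infty\}$ is a *partial $\Pi^1_1$ function* if the set $\{(k,m):f(k)=m<\infty\}$ is $\Pi^1_1$. These are the partial computable functions of hyperarithmetical theory. Let $\psi_0,\psi_1,\dots$ be their standard enumeration. The associated busy beaver function $B_*(N)$ is the largest finite value $\psi_e(k)$ with $e,k\le N$.

3. Let $b^k(N)$ be the largest rank of $H^k(G;\mathbf Z)$, among groups $G$ for which it is finitely generated and which have a presentation of length $\le N$. As in [16], the length is the number of generators plus the total length of the relators.

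**Theorem 5.1.** A function $f:\{3,4,\dots\}\to\mathbf N\cup\{\infty\}$ equals $k\mapsto\beta^k(G)$ for some finitely presented group $G$ if and only if it is a partial $\Pi^1_1$ function. In particular, the everywhere finite sequences of integral Betti numbers are exactly the hyperarithmetical functions.

**Theorem 5.2.** Let $k\ge3$. There is a computable function $\varphi$ such that $b^k(N)\le B_*(\varphi(N))$ and $B_*(N)\le b^k(\varphi(N))$ for all $N$. The function $b^k$ dominates every hyperarithmetical function.

The proofs rest on a way of expressing infinite conjunctions and disjunctions by linear equations over $\mathbf Z$.

A *system* is a computable set of *statements*. Each statement is declared to be either the conjunction or the disjunction of a uniformly computable set of statements, its *premises*. This set may be empty or infinite. A *valuation* assigns $0$ or $1$ to each statement, consistently with these declarations. A system is *well-founded* if it has no infinite chain of premises. It then has exactly one valuation.

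Let $\Phi$ run over the finite expressions built from statements and the constants $0,1$ using $\wedge$ and $\vee$. Call $\Phi$ *constant* if it contains no statements. Let $\Phi[i]$ be obtained by replacing each statement in $\Phi$ with the conjunction or disjunction of its premises with numbers $\le i$. For every valuation $v$ we have $v(\Phi[i])=v(\Phi)$ for all large $i$.

To a system $\mathcal S$ assign the recursively presented abelian group $A(\mathcal S)$ with the following generators and relations. There is a generator $t$, and a generator $x_\Phi$ for each $\Phi$. If $\Phi$ is constant with value $\epsilon$, impose $x_\Phi=\epsilon t$. Otherwise add generators $y_{\Phi,i}$, $i\ge0$, and impose
$$y_{\Phi,i}=x_\Phi-x_{\Phi[i]}+2^{i+1}y_{\Phi,i+1}.\tag{2}$$
Relations of this shape are familiar from the proof that $\mathbf Z$ is slender.

**Lemma 5.3.** Each valuation $v$ gives a homomorphism $h_v:A(\mathcal S)\to\mathbf Z$ with $h_v(t)=1$ and $h_v(x_\Phi)=v(\Phi)$. If $\mathcal S$ is well-founded, then $h_v$ generates $\mathrm{Hom}(A(\mathcal S),\mathbf Z)$.

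**Proof.** For the first assertion, send $y_{\Phi,i}$ to $0$ for large $i$ and solve (2) downwards.

For the second, it suffices to show that a homomorphism $h$ with $h(t)=0$ vanishes. Use induction on the largest ordinal rank of a statement in $\Phi$. By induction all $h(x_{\Phi[i]})$ are zero. With $c=h(x_\Phi)$ and $y_i=h(y_{\Phi,i})$, relation (2) becomes
$$y_{i+1}=(y_i-c)/2^{i+1}.$$
So the integers $y_i$ tend to $0$, and they vanish for large $i$. Hence $c=0$, and then all the $y_i$ vanish. QED.

**Proof of Theorem 5.1.** The inequality $\beta^k(G)\le m$ says that any $m+1$ homomorphisms $H_k(G)\to\mathbf Z$ are linearly dependent. By (BDM) this is a $\Pi^1_1$ condition. When it holds, the homomorphisms form a countable arithmetical set, so by (K1) they are hyperarithmetical.

Therefore $\beta^k(G)=m$ if and only if $\beta^k(G)\le m$ and there are $m$ independent hyperarithmetical homomorphisms. By (K2) this condition is $\Pi^1_1$, uniformly in $k$, $m$ and the presentation of $G$.

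Conversely, let $f$ be a partial $\Pi^1_1$ function and fix $k$. There are uniformly computable trees $T_0,T_1,\dots$, each containing the empty node, such that $T_m$ is well-founded exactly when $f(k)=m$. Let $T$ be the tree whose nodes of level $l$ are the tuples $(\sigma_0,\dots,\sigma_{l-1})$, where $\sigma_m\in T_m$ has length $l-m$. Order these nodes by extension in each coordinate.

The tree $T$ is well-founded exactly when $f(k)$ is finite. If $f(k)=m$, then fixing infinite paths in the other trees gives a strictly order preserving map $T_m\to T$. So in this case $\mathrm{rank}\,T_m\le\mathrm{rank}\,T$.

Let $\mathcal S$ be the system whose statements are the nodes of $T$, each being the disjunction of its children. Put $A'=A(\mathcal S)/\langle t\rangle$. If $T$ is well-founded, then $\mathrm{Hom}(A',\mathbf Z)=0$ by Lemma 5.3. Otherwise $\mathcal S$ has two different valuations: the zero valuation, and the one that records which nodes lie on infinite paths. The difference of the corresponding homomorphisms is a nonzero element of $\mathrm{Hom}(A',\mathbf Z)$.

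Next we use the usual comparison of ranks. Let $\mathcal S_m$ have statements $[\sigma\le\rho]$ and $[\sigma<\rho]$, for $\sigma\in T_m$ and $\rho\in T$, with
$$[\sigma\le\rho]=\bigwedge_{\sigma'}[\sigma'<\rho],\qquad[\sigma<\rho]=\bigvee_{\rho'}[\sigma\le\rho'].$$
Here $\sigma'$ and $\rho'$ run over the children of $\sigma$ and $\rho$. Let $A'_m$ be the quotient of $A(\mathcal S_m)$ by the relation $x_{[\emptyset\le\emptyset]}=t$.

Suppose that $f(k)$ is finite. Then $\mathcal S_m$ is well-founded. By induction on $\rho$, the statement $[\sigma\le\rho]$ is true exactly when $T_m$ is well-founded above $\sigma$ and $\mathrm{rank}\,\sigma\le\mathrm{rank}\,\rho$. So $[\emptyset\le\emptyset]$ is true exactly when $m=f(k)$. By Lemma 5.3, $\mathrm{Hom}(A'_m,\mathbf Z)$ is $\mathbf Z$ for $m=f(k)$ and zero for the other $m$.

Let $A_k$ be the quotient of
$$(A')^{(\infty)}\oplus\bigoplus_m(A'_m)^m$$
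by its torsion subgroup. It is recursively presented, uniformly in $k$. In both the finite and the infinite case, $\mathrm{Hom}(A_k,\mathbf Z)$ has rank $f(k)$. Now apply (BDM) to the sequence $A_3,A_4,\dots$. QED.

**Proof of Theorem 5.2.** We have
$$H^k(G;\mathbf Z)\cong\mathrm{Hom}(H_k(G),\mathbf Z)\oplus\mathrm{Ext}(H_{k-1}(G),\mathbf Z).$$
The second summand is a cotorsion group, so it is finite if it is finitely generated. Hence a finitely generated $H^k(G;\mathbf Z)$ has rank $\beta^k(G)$. We saw that $\beta^k(G)$ is a partial $\Pi^1_1$ function of the presentation. This gives the upper bound.

For the lower bound, the preceding construction computes from $e$ and $j$ a torsion-free group $A$ such that $\mathrm{Hom}(A,\mathbf Z)\cong\mathbf Z^{\psi_e(j)}$ whenever $\psi_e(j)$ is finite. By (BDM) we can compute a presentation of a group $G$ with $H_k(G)=A$ and $H_{k-1}(G)=0$. Then $H^k(G;\mathbf Z)=\mathrm{Hom}(A,\mathbf Z)$. Choose an increasing computable $\varphi$ that satisfies the upper bound and such that $\varphi(N)$ bounds the lengths of these presentations for $e,j\le N$.

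Finally, let $u$ be increasing and hyperarithmetical. The function $j\mapsto u(\varphi(j+1))+1$ is $\psi_e$ for some $e$. If $j\ge e$ and $\varphi(j)\le N<\varphi(j+1)$, then $b^k(N)\ge\psi_e(j)>u(N)$. QED.
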